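\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lq}{\mathbb{L}^q}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[Kraichnan noise and critical Besov data]{Well-posedness by Kraichnan noise for 2D Euler equations with vortex sheets and critical Besov data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
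We study the 2D Euler equations on $\R^2$ with a Kraichnan transport noise of any regularity index $\alpha\in(0,1)$. For every finite-energy initial velocity in a scaling-critical Besov space $B^{2\alpha-1+2/p}_{p,p}$, $p<\infty$, we prove strong existence, and pathwise uniqueness among all solutions that satisfy the energy inequality. The vorticity becomes bounded instantly.

Earlier uniqueness results need an initial vorticity that is locally in $L^{1/(1-\alpha)}$. Here it need not be a function: the result covers all $C^\gamma$ velocities with $\gamma>2\alpha-1$ and, for $\alpha<1/2$, bounded velocities and vortex sheets of arbitrary sign.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the Euler equations with transport noise on $[0,T]\times\R^2$,
\begin{equation}\label{eq:main}
\rd\omega+u\cdot\nabla\omega\,\rd t+\sum_k\sigma_k\cdot\nabla\omega\circ\rd W^k=0,\qquad \omega=\curl u,\quad \dv u=0.
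\end{equation}
The $W^k$ are independent Brownian motions. The covariance $Q(x-y)=\sum_k\sigma_k(x)\sigma_k(y)^\top$ is Kraichnan's: $\widehat Q(n)$ is a multiple of $\lan n\ran^{-2-2\alpha}(I-nn^\top/|n|^2)$, with $0<\alpha<1$. We prove that \eqref{eq:main} is well posed for finite-energy data in every critical Besov space with finite indices.

\textbf{Background.} Without noise, bounded vorticity gives uniqueness \cite{Yud}, and vortex sheets of one sign have global solutions \cite{Del}. Vortex sheets can, however, have infinitely many solutions that satisfy the energy inequality, as shown by Sz\'ekelyhidi \cite{Sz} and by Mengual and Sz\'ekelyhidi \cite{MS}.

Coghi and Maurelli \cite{CM} found that the Kraichnan noise produces a coercive term in the energy balance. They obtained weak existence for all $u_0\in L^2$. They obtained pathwise uniqueness when moreover $\omega_0\in L^1\cap L^p$, $p>3/2$ and $\max\{0,2/p-1\}<\alpha<\min\{1-1/p,1/2\}$. Jiao and Luo \cite{JL} reached $p>1$, $\alpha<\min\{1-1/p,1/2\}$. Bagnara and Galeati \cite{BG} then covered every $\alpha\in(0,1)$ and every $\omega_0\in\dot H^{-1}\cap L^p$ with $1/(1-\alpha)\le p<\infty$. Galeati, Luongo and Pappalettera \cite{GLP} gave a variant without the $\dot H^{-1}$ condition for $p\ge2$, and showed that such vorticities become bounded. See \cite{BGM} for the generalized SQG equations and \cite{LT} for the torus. To our knowledge, all uniqueness results for \eqref{eq:main} require $\omega_0$ to be locally in $L^{1/(1-\alpha)}$.

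\textbf{The main results.} At small scales, \eqref{eq:main} is asymptotically invariant under $u\mapsto \ell^{1-2\alpha}u(\ell^{2-2\alpha}t,\ell x)$, see \cite{BG}. The condition $\omega_0\in L^{1/(1-\alpha)}$ is critical for this scaling. So are the much weaker conditions $u_0\in B^{2\alpha-1+2/p}_{p,p}$ with $p$ large.

\begin{theorem}[Informal statement, see Theorem \ref{thm:main}]
Let $\alpha\in(0,1)$, and let $u_0\in L^2\cap B^{2\alpha-1+2/p}_{p,p}$ for some $p<\infty$. Then \eqref{eq:main} has a global strong solution, and no other solution with datum $u_0$ satisfies the energy inequality. Almost surely $\omega_t$ is bounded for $t>0$, and $t\|\omega_t\|_{L^\infty}\to0$ as $t\to0$.
\end{theorem}

No smallness is assumed. For the Kolmogorov value $\alpha=2/3$, the theorem applies to all finite-energy $C^\gamma$ velocities with $\gamma>1/3$, whereas \cite{BG} needs $\nabla u_0\in L^3$. For $\alpha<1/2$, it applies to all $u_0\in L^2\cap L^\infty$ and to signed vortex sheets (Corollary \ref{cor:data}).

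We do not reach the endpoint $p=\infty$, which would include $\gamma=2\alpha-1$ and vortex sheets at $\alpha=1/2$. Also, ``critical'' refers only to scaling: we prove no non-uniqueness result.

\textbf{The non-smooth Kraichnan model.} The main ingredient concerns the solution operator $S_{0,t}$ of the passive scalar equation \cite{LR}. In mean square, $S_{0,t}$ regularizes negative Sobolev norms as $e^{-t(-\Delta)^{1-\alpha}}$ does \cite{CM,GGM}. Interpolation with the maximum principle gives $L^q$ estimates, but with a gain of regularity of order $1/q$ only \cite{DGP}. For positive regularity, Bagnara and Pappalettera \cite{BP} showed that this loss is real. We show that it is absent for negative regularity.

\begin{theorem}[Informal statement, see Theorem \ref{thm:lin}]
Let $q<\infty$ be large and $0<a<2-\alpha$. If $f$ has frequencies of order $1/\lambda$, then for $t\le1$
\[
\|S_{0,t}f\|_{L^q(\Omega\times\R^2)}\lesssim\big(\lambda\, t^{-1/(2-2\alpha)}\big)^{a}\|f\|_{L^q}.
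\]
For $a<1$ the same holds in the presence of an adapted drift that is small in a critical norm.
\end{theorem}

\textbf{Idea and strategy of the proof.} We raise the exponent $a$ in small steps. The martingale part of $\|S_{0,t}f\|_{H^{-s}}^2$ has the same scaling as the dissipation, which is the obstacle to high moments. It is small, however, while the scalar is spread over many eddies, and the estimate with the current exponent guarantees this spreading. We thus get a better $L^2$-based bound, with high moments, at an intermediate time. An $L^1\to L^\infty$ estimate converts it into a better $L^q$ bound at the final time.

For \eqref{eq:main} we deduce a bound on the vorticity in a time-weighted norm, of the type used by Kato and Cannone \cite{Kato,Can} for the Navier--Stokes equations. For $\alpha\ge1/2$ we transport the dyadic blocks of $\omega_0$ separately, an idea of Vishik \cite{Vis}. For $\alpha<1/2$ we use Duhamel's formula. Finally we compare an arbitrary energy solution with regular ones through the relative energy, as in \cite{BG}. The regular data come from a splitting in the manner of Calder\'on \cite{Cal} and Barker \cite{Bar}.

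\textbf{Organization of the paper.} Section \ref{sec:set} contains the precise statements. Sections \ref{sec:lin} and \ref{sec:decay} treat the linear equation, Section \ref{sec:apriori} gives the nonlinear a priori estimate, and Section \ref{sec:proof} proves the main theorem. Two Fourier-analytic lemmas are proved in the appendices.

\textbf{Notation.} A stochastic basis is a filtered probability space $(\Omega,\F,(\F_t)_{t\ge0},P)$ with the usual conditions, carrying independent $(\F_t)$-Brownian motions $W^k$. We write $\|f\|_r$ for the $L^r(\R^2)$ norm, $\|F\|_{\Lq}=(\E\|F\|_q^q)^{1/q}$, $\lan\xi\ran=(1+|\xi|^2)^{1/2}$ and $x^\perp=(-x_2,x_1)$. The Leray projection is $\Pi$, and $L^2_\sigma=\Pi L^2$. We set $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,\rd x$ and identify a symbol with its Fourier multiplier.

The Littlewood--Paley blocks $\Delta_j$ have frequencies $|\xi|\le2$ for $j=0$ and $2^{j-1}\le|\xi|\le2^{j+1}$ for $j\ge1$. The $B^s_{p,r}$ norm is the $\ell^r$ norm of $(2^{js}\|\Delta_jf\|_p)_{j\ge0}$. We use Bernstein's inequalities and the standard embeddings freely \cite{BCD}. Throughout,
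\[
\beta=2-2\alpha.
\]

\section{Setting and main results}\label{sec:set}

\subsection{The Kraichnan covariance}
For $0<\mu\le1$ let
\[
Q(x)=\int_{\R^2}e^{in\cdot x}(\mu^2+|n|^2)^{-1-\alpha}P_n\,\rd n,\qquad P_n=I-\frac{nn^\top}{|n|^2}.
\]
In \eqref{eq:main} we take $\mu=1$; smaller values arise by rescaling. The normalizations of \cite{CM,BG} differ from this one by dilations of $x$ and $t$, which affect none of the statements. Write $Q(0)=2\nu I$. As in \cite[Lemma 2.5]{CM}, let $(\sigma_k)$ be an orthonormal basis of the reproducing kernel space of $Q$, which consists of the divergence-free $H^{1+\alpha}$ fields. Uniformly in $\mu$,
\begin{equation}\label{eq:Q}
|Q(0)-Q(z)|\lesssim|z|^{2\alpha},\qquad \Big\|\sum_ka_k\sigma_k\Big\|_{\dot H^{1+\alpha}}^2\lesssim\sum_ka_k^2 .
\end{equation}
From $Q(x-y)=\sum_k\sigma_k(x)\sigma_k(y)^\top$ we get
\[
\sum_k|\widehat{\dv(\sigma_k\theta)}(\xi)|^2=\int(\mu^2+|n|^2)^{-1-\alpha}|P_n\xi|^2|\hat\theta(\xi-n)|^2\rd n.
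\]
Hence the It\^o terms in the evolution of $\lan\theta,m\theta'\ran$, for an even symbol $m$, add up to
\begin{equation}\label{eq:corr}
\sum_k\lan\dv(\sigma_k\theta),m\dv(\sigma_k\theta')\ran+2\nu\lan\Delta\theta,m\theta'\ran=\lan\theta,(\A m)\theta'\ran,
\end{equation}
where
\[
\A m(\xi)=\int(\mu^2+|n|^2)^{-1-\alpha}|P_n\xi|^2\big(m(\xi+n)-m(\xi)\big)\rd n .
\]
The next lemma goes back to \cite{CM} for $s=1$ and to \cite{GGM} for $s<1$. We also need $s>1$, so we prove it in Appendix \ref{app:A}.

\begin{lemma}\label{lem:symbol}
Let $0<s<2-\alpha$. The following hold uniformly in $\mu$.
\begin{enumerate}
\item If $|\nabla^im(\xi)|\lesssim|\xi|^{-2s-i}$ for $i\le2$, then $|\A m(\xi)|\lesssim|\xi|^{\beta-2s}$. If $m\in C^2_b$, then $|\A m(\xi)|\lesssim|\xi|^2\|m\|_{C^2}$.
\item If $m=|\xi|^{-2s}$ or $m=\lan\xi\ran^{-2s}$, then $\A m(\xi)\le-c|\xi|^{\beta-2s}$ for large $|\xi|$, with $c>0$.
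\end{enumerate}
\end{lemma}

\subsection{Energy solutions}
Let $\mathcal D(u,v)=-\lan u,|\xi|^2\A(|\cdot|^{-2})v\ran$. By Lemma \ref{lem:symbol}, this symmetric form is continuous on $H^{1-\alpha}$, and
\begin{equation}\label{eq:coerc}
\mathcal D(u,u)\ge c\|u\|_{H^{1-\alpha}}^2-C\|u\|_2^2 .
\end{equation}

\begin{definition}\label{def:sol}
A solution to \eqref{eq:main} with datum $u_0\in L^2_\sigma$ is an adapted process $u$ starting from $u_0$, whose paths are weakly continuous in $L^2_\sigma$ and belong to $L^2(0,T;H^{1-\alpha})$, such that, with $\omega=\curl u$,
\begin{equation}\label{eq:vel}
\rd u+\Pi\dv(u\otimes u)\rd t+\sum_k\Pi(\omega\sigma_k^\perp)\rd W^k=\nu\Delta u\,\rd t\quad\text{in }H^{-3}.
\end{equation}
It is an energy solution if there is a c\`adl\`ag local martingale $M$ with $M_0=0$ such that, almost surely,
\begin{equation}\label{eq:EI}
\|u_t\|_2^2+\int_0^t\mathcal D(u_r,u_r)\rd r\le\|u_0\|_2^2+M_t\quad\text{for all }t\le T.
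\end{equation}
\end{definition}

The curl of \eqref{eq:vel} is the It\^o form of \eqref{eq:main} used in \cite[Definition 2.9]{CM}. The stochastic integral is well defined because $\sum_k\|\sigma_k\omega\|_{H^{-2}}^2\lesssim\|\omega\|_{H^{-1}}^2$, see \cite[Section 5]{CM}. A formal application of It\^o's formula gives \eqref{eq:EI} with equality. We use the norm
\[
\|u\|_{\mathcal E}^2=\sup_{t\le T}\|u_t\|_2^2+\int_0^T\|u_t\|_{H^{1-\alpha}}^2\rd t .
\]

\subsection{The existence and uniqueness result}

\begin{theorem}\label{thm:main}
Let $\alpha\in(0,1)$, $T>0$, $2\le p<\infty$ and $u_0\in L^2_\sigma\cap B^{2\alpha-1+2/p}_{p,p}$. On every stochastic basis the following hold.
\begin{enumerate}
\item There is an energy solution $u$ with datum $u_0$. It is adapted to the augmented filtration of $(W^k)_k$, is continuous in $L^2$, and satisfies \eqref{eq:EI} with equality.
\item Every energy solution with datum $u_0$ is indistinguishable from $u$. More generally, if $u^i$ are energy solutions whose data tend to $u_0$ in $L^2$, then $\|u^i-u\|_{\mathcal E}\to0$ in probability.
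\item Almost surely, $\sup_{0<t\le T}t\|\omega_t\|_\infty<\infty$ and $\lim_{t\to0}t\|\omega_t\|_\infty=0$.
\end{enumerate}
\end{theorem}

By embedding, every $B^{2\alpha-1+2/p}_{p,r}$ with $1\le p,r<\infty$ is allowed. The solutions in the uniqueness classes of \cite{CM,JL} are energy solutions, by Lemma \ref{lem:stab} below.

\begin{corollary}\label{cor:data}
The conclusions of Theorem \ref{thm:main} hold for $u_0\in L^2_\sigma$ in each of the following cases:
\begin{enumerate}
\item[(a)] $u_0\in B^\gamma_{\infty,\infty}$ for some $\gamma>2\alpha-1$;
\item[(b)] $\alpha<1/2$ and $u_0\in L^r$ for some $2/(1-2\alpha)\le r\le\infty$;
\item[(c)] $\omega_0$ is a signed measure and, for some $d>2\alpha$, $|\omega_0|(B_r(x))\le Cr^d$ for all $x$ and $r\le1$;
\item[(d)] $\omega_0\in L^r$ for some $1/(1-\alpha)\le r\le\infty$.
\end{enumerate}
\end{corollary}

A vortex sheet of bounded strength on finitely many compact Lipschitz graphs satisfies the bound in (c) with $d=1$.

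\begin{proof}
In case (a), interpolation with $L^2$ gives $\|\Delta_ju_0\|_p\lesssim2^{-j\gamma(1-2/p)}$, which suffices for large $p$. In case (b), $u_0\in L^p\subset B^0_{p,p}$ for $p=2/(1-2\alpha)$. In case (c), $\|\Delta_j\omega_0\|_\infty\lesssim2^{j(2-d)}$, so (a) holds with $\gamma=d-1$. In case (d), if $r>1/(1-\alpha)$, then (a) holds with $\gamma=1-2/r$. If $r=1/(1-\alpha)$, use $L^r\subset B^0_{r,p}\subset B^{2\alpha-2+2/p}_{p,p}$ with $p=\max\{r,2\}$.
\end{proof}

\section{The linear equation}\label{sec:lin}

For the rest of the paper, fix $q>\max\{p,2/\alpha,3/\beta\}$, with also $q>1/(1-2\alpha)$ if $\alpha<1/2$. Set
\[
\zeta=\frac1{q\beta},\qquad\kappa=1-2\zeta,\qquad\gamma_q=1-\frac2q .
\]
A \emph{drift} is a progressively measurable, divergence-free $b\in L^\infty(\Omega\times\R_+;W^{1,q})$. For $\eps\le1$, it is an \emph{$\eps$-drift} if $\|\nabla b_t\|_q\le\eps t^{-\kappa}$. We consider
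\begin{equation}\label{eq:lin}
\rd\theta+\dv(b\theta)\rd t+\sum_k\dv(\sigma_k\theta)\rd W^k=\nu\Delta\theta\,\rd t .
\end{equation}
Solutions are adapted and weakly continuous in $L^2$, with $\E\sup_t\|\theta_t\|_2^2<\infty$ on bounded intervals. In this section and the next, constants do not depend on $\mu$, on the drift or on the stochastic basis.

\subsection{Negative Sobolev norms}
The following lemma is proved in Appendix \ref{app:B}. The bound \eqref{eq:QV} says that the martingale is small unless $\theta$ is concentrated.

\begin{lemma}\label{lem:ito}
Let $1-\alpha\le s<2-\alpha$, and assume $s\le1$ if $b\ne0$. Let $\theta$ solve \eqref{eq:lin} and put $D=\|\theta\|_{H^{1-\alpha-s}}^2$. There is a continuous martingale $M$ such that
\begin{equation}\label{eq:ito}
\rd\|\theta\|_{H^{-s}}^2+2cD\,\rd t\le C\big(\|\theta\|_{H^{-s}}^2+\|\nabla b\|_q\|\theta\|_{H^{1/q-s}}^2\big)\rd t+\rd M
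\end{equation}
with $c>0$. For all $\delta>0$ and $\ell\in(0,1]$,
\begin{equation}\label{eq:QV}
\frac{\rd[M]}{\rd t}\le\big(D+\ell^{-\beta}\|\theta\|_{H^{-s}}^2\big)\big(\delta\|\theta\|_{H^{-s}}^2+C_\delta\ell^{2(s+\gamma_q)}\|\theta\|_q^2\big).
\end{equation}
\end{lemma}

Since $(1-\kappa)(1-\alpha)=1/q$, interpolation and Young's inequality give
\begin{equation}\label{eq:young}
C\|\nabla b\|_q\|\theta\|_{H^{1/q-s}}^2\le cD+C'\|\nabla b\|_q^{1/\kappa}\|\theta\|_{H^{-s}}^2 .
\end{equation}

\begin{lemma}\label{lem:S}
For every drift and every $f\in L^2(\Omega,\F_r;L^2)$, equation \eqref{eq:lin} has a unique solution $S_{r,t}f$, $t\ge r$, starting from $f$ at time $r$. Uniqueness also holds up to any stopping time. The operators $S_{r,t}$ are linear, preserve positivity and satisfy $S_{r',t}S_{r,r'}=S_{r,t}$. Almost surely, for all $t\ge r$,
\[
\|S_{r,t}f\|_m\le\|f\|_m\quad(1\le m\le\infty),\qquad|S_{r,t}f|^m\le S_{r,t}|f|^m\quad(1\le m<\infty),
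\]
the latter provided $|f|^m\in L^2(\Omega;L^2)$.
\end{lemma}

\begin{proof}
Uniqueness follows from \eqref{eq:ito} with $s=1$, \eqref{eq:young} and Gr\"onwall's lemma. It implies linearity and the composition rule.

For existence, mollify $b$ and the $\sigma_k$ in space, adjusting $\nu$ accordingly. The solution is then $f$ composed with the inverse of a measure-preserving stochastic flow \cite{Kun}, so it has the remaining properties. Since the equation is linear, any weak limit in $L^2(\Omega\times[r,T]\times\R^2)$ solves \eqref{eq:lin}. Those properties are closed convex conditions on $Sf$, or on the pair $(Sf,S|f|^m)$. They therefore pass to the limit for almost every $t$, and then to every $t$ for the weakly continuous version.
\end{proof}

In particular, for fixed $r$, almost surely $\|\theta_t\|_m\le\|\theta_r\|_m$ for all $t\ge r$. We call this property \emph{monotonicity}.

\begin{remark}[Rescaling and restarting]\label{rem:scale}
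For $r\ge0$ and $0<\ell\le1$, the function $\theta(r+\ell^\beta t,\ell x)$ solves \eqref{eq:lin} with $\mu$, $\sigma_k$, $b$ replaced by $\ell\mu$, $\ell^{-\alpha}\sigma_k(\ell x)$, $\ell^{\beta-1}b(r+\ell^\beta t,\ell x)$ and with rescaled Brownian motions. This maps $\eps$-drifts to $\eps$-drifts. So each estimate for $S_{0,1}$ yields one for $S_{r,r+\ell^\beta}$. An estimate for deterministic data also holds, conditionally on $\F_r$, for $\F_r$-measurable data. To see this, apply it under $P(\,\cdot\mid A)$, $A\in\F_r$, and approximate by simple data.
\end{remark}

We treat two settings at once. With a drift we put $\bar a=1$, and for $b=0$ we put $\bar a=2-\alpha$.

\begin{lemma}\label{lem:Y}
Let $1-\alpha\le s<\bar a$ and $\lambda\in(0,1]$. Let $b$ be an $\eps$-drift, let $f\in L^2$ be deterministic, and let $\theta_t=S_{0,t}f$. Then $Y=\|\theta\|_{H^{-s}}^2+\lambda^{2s}\|f\|_2^2$ satisfies
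\[
\rd Y+cD\,\rd t\le\phi Y\rd t+\rd M\quad\text{on }[0,1],
\]
where $\phi\ge0$ is deterministic and $\exp\int_0^1\phi\le C\lambda^{-C\eps}$.
\end{lemma}

\begin{proof}
For $t>\lambda^\beta$, \eqref{eq:young} allows $\phi=C(1+\eps/t)$. For $t\le\lambda^\beta$, use
\[
\lan\xi\ran^{2/q-2s}\le\lambda^{-2/q}(\lan\xi\ran^{-2s}+\lambda^{2s})
\]
and $\|\theta\|_2\le\|f\|_2$. This allows $\phi=C(1+t^{-\kappa}\lambda^{-2/q})$, whose integral over $[0,\lambda^\beta]$ is bounded.
\end{proof}

\subsection{Gain of integrability}
Anomalous integrability was established in \cite{DGP,GLP}, and the iteration below is the one of \cite{GLP}. We add a bound on high moments.

\begin{lemma}\label{lem:ultra}
If $\eps$ is small enough, then for every $\eps$-drift, $\lambda\in(0,1]$ and deterministic $f\in L^1\cap L^\infty$,
\begin{gather}
\E\|S_{0,1}f\|_2^2\lesssim\lambda^{-\beta/2}\big(\|f\|_{H^{\alpha-1}}^2+\lambda^\beta\|f\|_2^2\big),\label{eq:L2}\\
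\|S_{0,1}f\|_{\Lq}\lesssim\|f\|_1,\qquad\E\|S_{0,1}f\|_\infty^q\lesssim\|f\|_q^q.\label{eq:ultra}
\end{gather}
\end{lemma}

\begin{proof}
For $s=1-\alpha$ we have $D=\|\theta\|_2^2$, so Lemma \ref{lem:Y} and monotonicity give \eqref{eq:L2}.

Now let $f\ge0$ with $\|f\|_1=1$. For any $g$ we have $\|g\|_{H^{\alpha-1}}^2\lesssim\lambda^\beta\|g\|_2^2+\lambda^{-2}\|g\|_1^2$. Insert this in \eqref{eq:L2}, with $\lambda$ a small constant, and rescale to $[t,2t]$. Then $y(t)=t^{2/\beta}\E\|\theta_t\|_2^2$ satisfies $y(2t)\le y(t)/2+C$. As $y$ is bounded on $(0,1]$, we get $y\le2C$.

Let $r_n=1-2^{-n}$ and $m=2^n$. Since $\theta_{r_{n+1}}^m\le S_{r_n,r_{n+1}}\theta_{r_n}^m$, the bound just proved gives
\[
\E\big[\|\theta_{r_{n+1}}\|_{2m}^{2m}\mid\F_{r_n}\big]\le C2^{2n/\beta}\|\theta_{r_n}\|_m^{2m}.
\]
By Jensen's inequality, $\E\|\theta_{r_{n+1}}\|_{2m}\le(C2^{2n/\beta})^{1/(2m)}\E\|\theta_{r_n}\|_m$. The product of these factors converges, so $\E\|\theta_1\|_\infty\le C$ by monotonicity and Fatou's lemma. Applied to $|f|^q$, this gives the second bound in \eqref{eq:ultra}.

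By rescaling, $\E[\|\theta_{(i+1)/n}\|_\infty\mid\F_{i/n}]\le C_1n^{2/\beta}$ for $0\le i<n$. If $\|\theta_1\|_\infty>2C_1n^{2/\beta}$, then by monotonicity the same inequality holds at each of the times $1/n,\dots,1$. This has probability at most $2^{-n}$. So all moments of $\|\theta_1\|_\infty$ are bounded. The first bound in \eqref{eq:ultra} follows from $\|\theta_1\|_q^q\le\|\theta_1\|_\infty^{q-1}$ and $|Sf|\le S|f|$.
\end{proof}

\section{Decay of oscillations in $L^q$}\label{sec:decay}

Fix a smooth radial probability density $\rho$ supported in $B_{1/4}(0)$, so that $\hat\rho>0$ on $\{|\xi|\le4\}$. Let $\rho_\ell=\ell^{-2}\rho(\cdot/\ell)$, let $\rho_0$ be the Dirac mass, and put $T_\lambda g=\lambda^2(\Delta\rho_\lambda)*g$. Then $T_\lambda$ is bounded on every $L^m$, uniformly in $\lambda$, and $\|T_\lambda g\|_{H^{-s}}\lesssim\lambda^s\|g\|_2$ for $0\le s\le2$. Dividing by the symbols, we obtain for all $m\in[1,\infty]$
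\begin{equation}\label{eq:LP}
\begin{gathered}
\Delta_jf=T_{2^{-j}}g_j\ \text{ with }\ \|g_j\|_m\lesssim\|\Delta_jf\|_m\quad(j\ge1),\\
\|\Delta_jf\|_m\lesssim\|\rho_{2^{-j}}*f\|_m\quad(j\ge0).
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:lin}
For every $0<a<\bar a$ there is $\eps>0$ such that, for all $\eps$-drifts, $\lambda\in(0,1]$, $\ell,t\in[0,1]$ and deterministic $g\in L^2\cap L^q$,
\[
\|\rho_\ell*S_{0,t}T_\lambda g\|_{\Lq}\lesssim\Big(\frac{\lambda}{\max\{\lambda,\ell,t^{1/\beta}\}}\Big)^a\|g\|_q .
\]
\end{theorem}

The proof needs two lemmas. Put $\ell_t=\max\{\lambda,t^{1/\beta}\}$.

\begin{lemma}\label{lem:mom}
Let $1-\alpha\le s<\bar a$ and $\eta>0$. If $\eps$ is small enough, then for all $\eps$-drifts, $0<\lambda\le h\le1$ and deterministic $f\in L^2\cap L^q$, the solution $\theta_t=S_{0,t}f$ satisfies
\begin{multline*}
\Big\|\sup_{t\le h^\beta}\|\theta_t\|_{H^{-s}}\Big\|_{L^q(\Omega)}\\
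\lesssim\lambda^{-\eta}\Big(\|f\|_{H^{-s}}+\lambda^s\|f\|_2+\Big\|\sup_{t\le h^\beta}\ell_t^{s+\gamma_q}\|\theta_t\|_q\Big\|_{L^q(\Omega)}\Big).
\end{multline*}
\end{lemma}

\begin{proof}
In the notation of Lemma \ref{lem:Y}, let $w_t=\exp(-\int_0^t(\phi_r+\frac\eta2\ell_r^{-\beta})\rd r)$. For small $\eps$ we have $\lambda^{2\eta}\lesssim w_t\le1$. With suprema and integrals taken over $[0,h^\beta]$, put
\[
X=\sup w_tY_t+\int w_t(D_t+\ell_t^{-\beta}Y_t)\rd t,\qquad Z=\sup\ell_t^{2(s+\gamma_q)}\|\theta_t\|_q^2 .
\]
The random variable $X$ is bounded, since $D\le\|f\|_2^2$. Let $\tilde M_t=\int_0^tw\,\rd M$. Lemma \ref{lem:Y} gives $X\le C_\eta(Y_0+\sup|\tilde M|)$, and \eqref{eq:QV} with $\ell=\ell_t$ gives
\[
[\tilde M]_{h^\beta}\le X(\delta X+C_\delta Z)\le2\delta X^2+C'_\delta Z^2 .
\]
Apply the Burkholder--Davis--Gundy inequality in $L^{q/2}(\Omega)$ and take $\delta$ small, to absorb the term in $X$. We obtain $\|X\|_{L^{q/2}(\Omega)}\lesssim Y_0+\|Z\|_{L^{q/2}(\Omega)}$, which implies the claim.
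\end{proof}

\begin{lemma}\label{lem:loc}
Let $b$ be a $1$-drift, let $\ell,t\in[0,1]$, $\lambda\in(0,1]$, $0\le a\le2$, and put $Lg=\rho_\ell*S_{0,t}T_\lambda g$. Suppose that $\|Lg\|_{\Lq}\lesssim\lambda^a\|g\|_q$ whenever $g$ is supported in a unit square. Then, for every $\eta>0$, $\|Lg\|_{\Lq}\lesssim_\eta\lambda^{a-\eta}\|g\|_q$ for all $g\in L^2\cap L^q$.
\end{lemma}

\begin{proof}
Let $\theta,\theta'\ge0$ solve \eqref{eq:lin} with deterministic data. Let $w$ be smooth and even, with all derivatives of order $\ge0$ integrable. By It\^o's formula, the time derivative of $\E\iint w(x-y)\theta(x)\theta'(y)$ is
\[
\E\iint\big[(b(x)-b(y))\cdot\nabla w(x-y)+(Q(0)-Q(x-y)):\nabla^2w(x-y)\big]\theta(x)\theta'(y).
\]
Morrey's inequality gives $|b_t(x)-b_t(y)|\lesssim t^{-\kappa}|x-y|^{\gamma_q}$. If $|\nabla^iw|\lesssim\lan z\ran^{-i}w$ for $i=1,2$, then \eqref{eq:Q} and Gr\"onwall's lemma give
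\begin{equation}\label{eq:two}
\E\iint w(x-y)\theta_t(x)\theta'_t(y)\lesssim\iint w(x-y)\theta_0(x)\theta'_0(y).
\end{equation}
For $N\ge3$ this applies to $w=\lan z\ran^{-N}$. It extends to $w=\lan z\ran^N$ through the approximations $\lan z\ran^N\lan z/R\ran^{-N-3}$, $R\to\infty$.

For $i\in\mathbb Z^2$ let $p_i=\rho_\ell*S_{0,t}1_{B_3(i)}$. Then $p_i\ge0$ and $\sum_ip_i\le C$. Convolution with $\rho_\ell$ changes the weights $\lan z\ran^{\pm N}$ by bounded factors. So the Cauchy--Schwarz inequality and \eqref{eq:two} give
\begin{align*}
\E\Big(\int p_i\wedge p_j\Big)^2&\le\Big(\E\iint\lan x-y\ran^Np_i(x)p_i(y)\Big)^{\frac12}\Big(\E\iint\frac{p_i(x)p_j(y)}{\lan x-y\ran^{N}}\Big)^{\frac12}\\
&\lesssim\lan i-j\ran^{-N/2}.
\end{align*}

By density we may assume that $g$ has compact support. Let $g_j=g1_{j+[0,1)^2}$, with $j$ in a finite set. Then $|T_\lambda g_j|\lesssim\lambda^{-1}\|g_j\|_q1_{B_3(j)}$, so $|Lg_j|\lesssim\lambda^{-1}\|g_j\|_qp_j$. At a given point of $\Omega\times\R^2$, let $i_0$ maximize $p_i$, so that $p_j=p_{i_0}\wedge p_j$. For $R\ge1$, split $\sum_jLg_j$ according to whether $|j-i_0|\le R$, and apply H\"older's inequality to each part:
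\[
|Lg|^q\lesssim R^{2q}\sum_j|Lg_j|^q+\lambda^{-q}\sum_j\|g_j\|_q^q\sum_{i:\,|i-j|>R}p_i\wedge p_j .
\]
Integrating, we get $\|Lg\|_{\Lq}\lesssim_N(R^2\lambda^a+\lambda^{-1}R^{-N})\|g\|_q$ for every $N$. Take $R=\lambda^{-\eta/2}$ and $N$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Fix $s\in[1-\alpha,\bar a)$. Call $a\in(0,s)$ \emph{good} if, for some $\eps>0$, all $\eps$-drifts satisfy
\begin{equation}\label{eq:good}
\|S_{0,1}T_\lambda g\|_{\Lq}\lesssim\lambda^a\|g\|_q\qquad(0<\lambda\le1).
\end{equation}

\textbf{Step 1:} \emph{A first good exponent.} By \eqref{eq:L2}, the operator $S_{0,1}T_\lambda$ has norm $O(\lambda^{\beta/4})$ from $L^2$ to $L^2(\Omega\times\R^2)$. It is bounded from $L^\infty$ to $L^\infty(\Omega\times\R^2)$. By the Riesz--Thorin theorem, $\beta/(2q)$ is good.

\textbf{Step 2:} \emph{Consequences of a good exponent $a$.} Interpolating \eqref{eq:good} with the first bound in \eqref{eq:ultra} gives
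\[
\|S_{0,1}T_\lambda g\|_{\Lq}\lesssim\lambda^{a\vartheta}\|g\|_2,\qquad\vartheta=\frac q{2(q-1)}.
\]
Let $r\le1/2$ and let $F$ be $\F_r$-measurable. By \eqref{eq:LP} and Remark \ref{rem:scale},
\begin{equation}\label{eq:twobounds}
\|S_{r,1}\Delta_jF\|_{\Lq}\lesssim\min\big\{2^{-ja}\|F\|_{\Lq},\ 2^{j(s-a\vartheta)}\|F\|_{L^q(\Omega;H^{-s})}\big\}.
\end{equation}
For bounded $j$, this is just the $L^q$ contraction and Bernstein's inequality.

Now let $g$ be supported in a unit square, with $\|g\|_q=1$ and hence $\|g\|_2\le1$. Let $\theta_t=S_{0,t}T_\lambda g$. Rescaling \eqref{eq:good} gives $\|\theta_t\|_{\Lq}\lesssim(\lambda/\ell_t)^a$. Cut $[0,h^\beta]$ at the times $(2^i\lambda)^\beta$, $i\ge0$, use monotonicity on each piece, and sum the geometric series. This bounds the last term in Lemma \ref{lem:mom} by $Ch^{s+\gamma_q}(\lambda/h)^a$. So, for any $\eta>0$ and small $\eps$,
\begin{equation}\label{eq:weak}
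\Big\|\sup_{t\le h^\beta}\|\theta_t\|_{H^{-s}}\Big\|_{L^q(\Omega)}\lesssim\lambda^{-\eta}\big(\lambda^s+h^{s+\gamma_q}(\lambda/h)^a\big),\qquad\lambda\le h\le1 .
\end{equation}

\textbf{Step 3:} \emph{Improving the exponent.} Since $q>2/\alpha$,
\[
\gamma_q-a(1-\vartheta)=\gamma_q\Big(1-\frac a{2-2/q}\Big)\ge\gamma_q\Big(1-\frac{2-\alpha}{2-2/q}\Big)=:4\delta>0 .
\]
Choose $h=\lambda^{(s-a)/(s-a+\gamma_q)}$, which makes the two terms in \eqref{eq:weak} equal. Note that $\lambda\le h\le\lambda^{(s-a)/3}$. We may assume that $\lambda$ is so small that $r=h^\beta\le1/2$.

Write $\theta_1=\sum_jS_{r,1}\Delta_j\theta_r$. Use the first bound of \eqref{eq:twobounds} when $2^j>h^{-1-\delta}$, and the second otherwise:
\begin{align*}
\|\theta_1\|_{\Lq}&\lesssim(\lambda/h)^a\big(h^{a(1+\delta)}+\lambda^{-\eta}h^{s+\gamma_q-(1+\delta)(s-a\vartheta)}\big)\\
&=\lambda^a\big(h^{a\delta}+\lambda^{-\eta}h^{\gamma_q-a(1-\vartheta)-\delta(s-a\vartheta)}\big)\lesssim\lambda^{a-\eta}h^{a\delta}.
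\end{align*}
The last step uses $a<s<2$. By Lemma \ref{lem:loc}, with $\eta$ small, $a+\delta a(s-a)/4$ is good. The iterates of this map increase to $s$. Hence every $a<s$ is good.

\textbf{Step 4:} \emph{Conclusion.} If the maximum in the statement is $\lambda$, use the $L^q$ contraction. If it is $t^{1/\beta}$, rescale \eqref{eq:good}. If it is $\ell$, rescale so that $\ell=1$. Then $\|\rho*\theta_t\|_q\lesssim\|\theta_t\|_{H^{-s}}$, so \eqref{eq:weak} with $h=1$ and Lemma \ref{lem:loc} give the bound $\lambda^{a-2\eta}\|g\|_q$. Since $\eta>0$ and $a<s<\bar a$ are arbitrary, the theorem follows.
\end{proof}

\section{Regular approximations and a priori estimates}\label{sec:apriori}

\subsection{Regular solutions}
Let $v_0\in C_c^\infty$ be divergence-free. We use two known results, valid for all $\alpha\in(0,1)$.
\begin{itemize}
\item On some stochastic basis there is a solution with datum $v_0$ whose vorticity lies in $L^\infty(\Omega\times[0,T];L^1\cap L^q)\cap L^2(\Omega\times[0,T];\dot H^{-1}\cap H^{-\alpha})$. This is \cite[Theorem 2.11]{CM} together with the existence part of \cite[Theorem 2.12]{CM}, whose proof does not use the restrictions on the exponents; see also \cite{JL}.
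\item Since $q\ge1/(1-\alpha)$, strong existence and pathwise uniqueness hold for vorticities in $L^\infty(\Omega\times[0,T];L^q)\cap L^2(\Omega\times[0,T];\dot H^{-1}\cap\dot H^{-\alpha})$ \cite[Theorem 1.1]{BG}.
\end{itemize}
By the Yamada--Watanabe theorem, a solution $v$ as in the first item exists on every stochastic basis and is adapted to the noise. We call it a \emph{regular solution}. By the Hardy--Littlewood--Sobolev and Calder\'on--Zygmund inequalities, $v$ is a drift. Its vorticity, denoted by $\omega$ in this section, solves \eqref{eq:lin} with $b=v$, so monotonicity applies to it.

\subsection{The a priori estimate}
For a regular solution, $j\ge0$ and $R\ge1$, put
\begin{gather*}
t_j=2^{-j\beta},\qquad c_j=t_j^\kappa\|\Delta_j\omega_0\|_q,\qquad U_j=t_j^\kappa\|\omega_{t_j}\|_q,\\
e(t)=Rt^{\zeta/2}+\sum_{j\ge0}\min\{t/t_j,\,t_j/t\}^{\zeta/2}c_j .
\end{gather*}
Note that $e(r)\le(t/r)^{\zeta/2}e(t)$ for $r\le t$. Given $\eps\le1$, define the stopping time
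\[
\tau=\inf\{t_j:U_j>\eps\}\wedge\inf\{t:\|v_t\|_2>R\}\wedge(\eps/R)^{1/\kappa}.
\]
By monotonicity,
\begin{equation}\label{eq:small}
\|\omega_t\|_q+\|v_t\|_2\le5\eps t^{-\kappa}\qquad\text{for }0<t<\tau .
\end{equation}

\begin{proposition}\label{prop:apriori}
There are $\eps,C>0$, depending only on $\alpha$ and $q$, such that for $0<t\le1$
\[
t^\kappa\|1_{t\le\tau}\,\omega_t\|_{\Lq}+t\,\|1_{t\le\tau}\,\omega_t\|_{L^q(\Omega;L^\infty)}\le Ce(t).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:small}, $b=v1_{t<\tau}$ is a $C\eps$-drift. Let $S^b$ be its solution operator. On $\{t\le\tau\}$,
\[
\omega_t=S^b_{0,t}\omega_0=S^b_{t/2,t}(1_{t/2\le\tau}\omega_{t/2}).
\]
By the second bound of \eqref{eq:ultra}, rescaled, the second term in the statement is at most $Ct^\kappa\|1_{t/2\le\tau}\omega_{t/2}\|_{\Lq}$. It is therefore enough to bound the first term.

\emph{Case $\alpha\ge1/2$.} Theorem \ref{thm:lin} applies to $S^b$ with $a=\beta-1/q<1$. With \eqref{eq:LP} and $\kappa>\zeta$, it gives
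\[
t^\kappa\|S^b_{0,t}\omega_0\|_{\Lq}\lesssim\sum_j(t/t_j)^\kappa\min\{1,(t_j/t)^{1-\zeta}\}c_j\le e(t).
\]

\emph{Case $\alpha<1/2$.} Let $S$ be the operator without drift. Put $\varsigma_1=\beta-3/q$, $X_0=L^q$ and $X_{\varsigma_1}=B^{-\varsigma_1}_{q,1}$. For $\varsigma\in\{0,\varsigma_1\}$ and $\F_r$-measurable $F$, we claim
\begin{equation}\label{eq:X}
\|S_{r,t}\Delta_jF\|_{L^q(\Omega;X_\varsigma)}\lesssim2^{-j\beta}L^{\varsigma-\beta}\|\Delta_jF\|_{\Lq},\qquad L=\max\{2^{-j},(t-r)^{1/\beta}\}.
\end{equation}
For $\varsigma=0$ this is Theorem \ref{thm:lin} with $a=\beta<2-\alpha$. The same theorem and \eqref{eq:LP} give
\[
\|\Delta_iS_{r,t}\Delta_jF\|_{\Lq}\lesssim2^{-j\beta}\max\{2^{-i},L\}^{-\beta}\|\Delta_jF\|_{\Lq}.
\]
Multiplying by $2^{-i\varsigma_1}$ and summing over $i$ proves \eqref{eq:X} for $\varsigma=\varsigma_1$.

Next let $N_r=1_{r<\tau}\dv(v_r\omega_r)=1_{r<\tau}\curl\dv(v_r\otimes v_r)$. For $r<\tau$, \eqref{eq:small} and Bernstein's inequality give
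\[
\|\Delta_kv_r\|_q\lesssim2^{-k}\eps r^{-\kappa},\qquad\|\Delta_iv_r\|_\infty\lesssim2^{i(\beta-1-1/q)}(\|\omega_r\|_{X_{\varsigma_1}}+R).
\]
Since $0<\beta-1-1/q<1$,
\begin{equation}\label{eq:N}
\begin{aligned}
\|\Delta_jN_r\|_q&\lesssim1_{r<\tau}2^{2j}\sum_{k\ge j-3}\sum_{i\le k}\|\Delta_kv_r\|_q\|\Delta_iv_r\|_\infty\\
&\lesssim2^{j(\beta-1/q)}\eps r^{-\kappa}(1_{r<\tau}\|\omega_r\|_{X_{\varsigma_1}}+R).
\end{aligned}
\end{equation}

By the stochastic Fubini theorem,
\[
\theta^n_t=S_{0,t}\omega_0-\sum_{j\le n}\int_0^tS_{r,t}\Delta_jN_r\,\rd r
\]
solves the driftless equation with source $-\sum_{j\le n}\Delta_jN$. Up to time $\tau$, the difference $\omega-\theta^n$ solves it with zero datum and source $-\sum_{j>n}\Delta_jN$. This source tends to $0$ in $L^2(\Omega\times[0,1];H^{-1})$. Inequality \eqref{eq:ito} with $s=1$, with the $H^{-1}$ pairing against the source added, gives $(\omega-\theta^n)_{t\wedge\tau}\to0$ in $L^2(\Omega;H^{-1})$. By Fatou's lemma, bounds on $\theta^n_t$ that are uniform in $n$ pass to $1_{t\le\tau}\omega_t$.

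Put
\[
\Phi(t)=t^\kappa\|1_{t\le\tau}\omega_t\|_{\Lq}+t^\zeta\big(\|1_{t\le\tau}\omega_t\|_{L^q(\Omega;X_{\varsigma_1})}+R\big).
\]
Apply \eqref{eq:X} and \eqref{eq:N} and sum over $j$, using $\beta-\varsigma\ge3/q$. We get
\[
\|1_{t\le\tau}\omega_t\|_{L^q(\Omega;X_\varsigma)}\lesssim t^{\varsigma/\beta-\kappa}e(t)+\eps\int_0^t(t-r)^{\varsigma/\beta+\zeta-1}r^{\zeta-1}\Phi(r)\,\rd r .
\]
The number $\Lambda=\sup_{0<t\le1}\Phi(t)/e(t)$ is finite, because $\omega$ is bounded in $L^q$. Since $\Phi(r)\le\Lambda(t/r)^{\zeta/2}e(t)$, the integral is at most $C\Lambda t^{\varsigma/\beta-\kappa}e(t)$. As $\kappa-\varsigma_1/\beta=\zeta$, we conclude that $\Lambda\le C+C\eps\Lambda$. For small $\eps$ this gives $\Lambda\le2C$.
\end{proof}

\subsection{Initial conditions}

\begin{lemma}\label{lem:data}
Let $u_0$ be as in Theorem \ref{thm:main}. There are divergence-free $v_0^n\in C^\infty_c$ and a sequence $\bar c\in\ell^q$ such that $c^n_j=t_j^\kappa\|\Delta_j\curl v_0^n\|_q$ satisfies
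\[
\|u_0-v_0^n\|_2\lesssim2^{-\alpha n},\qquad c_j^n\le\bar c_j,\qquad\sum_jc^n_j=o(n).
\]
\end{lemma}

\begin{proof}
Let $f_j=\Delta_ju_0$ and $a_j=2^{j(2\alpha-1+2/p)}\|f_j\|_p$, so that $(a_j)\in\ell^p$. Put
\[
\Lambda_j=2^{j(1-2\alpha-2\alpha/p)},\qquad g_j=f_j1_{|f_j|\le\Lambda_j}.
\]
We have $\|f_j-g_j\|_2^2\le\Lambda_j^{2-p}\|f_j\|_p^p$ and $\|g_j\|_q^q\le\Lambda_j^{q-p}\|f_j\|_p^p$. With $\delta=2\alpha(1/p-1/q)$, these bounds and Bernstein's inequality give
\[
\|f_j-g_j\|_2\lesssim2^{-\alpha j},\qquad2^jt_j^\kappa\|g_j\|_q\lesssim2^{-\delta j},\qquad2^jt_j^\kappa\|f_j\|_q\lesssim a_j .
\]
Choose $n'>n$ with $\|\sum_{j>n'}f_j\|_2\le2^{-n}$. Let $v_0^n\in C_c^\infty$ be divergence-free and within $2^{-n}$, in $H^3$, of
\[
\sum_{j\le n}f_j+\sum_{n<j\le n'}\Pi(\Delta_{j-1}+\Delta_j+\Delta_{j+1})g_j .
\]
The $L^2$ bound follows, and $c_j^n\lesssim1_{j\le n+1}\sum_{|i-j|\le1}a_i+2^{-\delta j}$. Since $(a_i)\in\ell^q$ and $a_i\to0$, the other two claims hold.
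\end{proof}

\section{Existence and uniqueness}\label{sec:proof}

\begin{lemma}\label{lem:stab}
Let $v$ be a solution whose vorticity has paths in $L^\infty(0,T;L^1\cap L^r)$, for some $1/(1-\alpha)\le r<\infty$. Then $v$ is continuous in $L^2$ and satisfies \eqref{eq:EI} with equality and with continuous $M$.

If $r=q$, put $A_t=C\int_0^t(1+\|\curl v\|_q^{1/\kappa})$, with $C$ large enough. Then every energy solution $u$ on the same basis satisfies
\begin{equation}\label{eq:stab}
P(\|u-v\|_{\mathcal E}^2>\delta)\le P(e^{A_T}>K)+CK\delta^{-1}\|u_0-v_0\|_2^2\qquad(\delta,K>0).
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be any solution, and let $\chi=e^{-\eta|\xi|^2}$. Apply It\^o's formula to $\lan u,\chi v\ran$, using \eqref{eq:corr} with $m=|\xi|^{-2}\chi$. Up to a continuous local martingale, the differential is
\[
\big[\lan\curl u,(\A m)\curl v\ran+\lan(u\cdot\nabla)\chi v,u\ran-\lan(v\cdot\nabla)v,\chi u\ran\big]\rd t .
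\]
Let $\eta\to0$, path by path. The first term tends to $-\mathcal D(u,v)$ in $L^1(0,T)$, by Lemma \ref{lem:symbol} and dominated convergence. The other two converge in $L^1(0,T)$, because $\nabla v\in L^\infty_tL^r$ and $u,v\in L^2_tH^{1-\alpha}\subset L^2_tL^{2r/(r-1)}$. With $w=u-v$, their sum tends to $\lan(w\cdot\nabla)v,u\ran=\lan(w\cdot\nabla)v,w\ran$. Also $\lan u,\chi v\ran\to\lan u,v\ran$ uniformly in time, since $v$ is bounded in $H^s$ for some $s>0$.

Hence the martingale parts converge uniformly, and their limit is a continuous local martingale $M'$. Thus
\[
\rd\lan u,v\ran=\big[-\mathcal D(u,v)+\lan(w\cdot\nabla)v,w\ran\big]\rd t+\rd M'.
\]
Taking $u=v$ gives the energy equality. So $\|v_t\|_2$ is continuous, and $v$ is continuous in $L^2$.

Now let $u$ be an energy solution and $r=q$. Expanding $\|w\|_2^2$ gives
\[
\|w_t\|_2^2+\int_0^t\mathcal D(w,w)\le\|w_0\|_2^2-2\int_0^t\lan(w\cdot\nabla)v,w\ran+M_t
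\]
for a local martingale $M$. The Sobolev and Calder\'on--Zygmund inequalities give
\[
|\lan(w\cdot\nabla)v,w\ran|\lesssim\|\curl v\|_q\|w\|_{H^{1/q}}^2\lesssim\|\curl v\|_q\|w\|_2^{2\kappa}\|w\|_{H^{1-\alpha}}^{2-2\kappa}.
\]
Let $X_t=\|w_t\|_2^2+\frac c2\int_0^t\|w\|_{H^{1-\alpha}}^2$. By \eqref{eq:coerc} and Young's inequality,
\[
X_t\le Z_t:=\|w_0\|_2^2+\int_0^tX\,\rd A+M_t .
\]
Therefore $0\le e^{-A_t}Z_t\le\|w_0\|_2^2+\int_0^te^{-A}\rd M$. The maximal inequality for non-negative local martingales gives \eqref{eq:stab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $v^n$ be the regular solutions with the data of Lemma \ref{lem:data}. A superscript $n$ marks the associated objects, and $\eps$ is fixed by Proposition \ref{prop:apriori}. We have
\[
e^n(t_j)=R2^{-j/(2q)}+\sum_i2^{-|i-j|/(2q)}c_i^n .
\]
So, for fixed $R$, $e^n(t_j)\le\bar e_j$ for some $\bar e\in\ell^q$, and $\sum_je^n(t_j)=o(n)$.

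\textbf{Step 1:} \emph{The stopping times do not degenerate.} Comparing $v^n$ with the zero solution in \eqref{eq:stab} gives $P(\sup_{t\le1}\|v^n_t\|_2>R)\le CR^{-2}$. Let $t_J<(\eps/R)^{1/\kappa}$. Outside the event just estimated, $\tau^n\le t_J$ forces $\tau^n=t_j$ and $U_j^n>\eps$ for some $j\ge J$. By Proposition \ref{prop:apriori} and Markov's inequality,
\begin{equation}\label{eq:tau}
\sup_nP(\tau^n\le t_J)\le CR^{-2}+C\sum_{j\ge J}\bar e_j^{\,q}.
\end{equation}
This is as small as we like if we take first $R$ and then $J$ large.

\textbf{Step 2:} \emph{The stability constants grow subexponentially.} On $\{\tau^n>t_J\}$ we have $U_j^n\le1$ for $j\ge J$. By monotonicity, on this event
\[
\int_0^T\|\omega^n_t\|_q^{1/\kappa}\rd t\le\frac T{t_J}+4\sum_{j>J}1_{t_j\le\tau^n}U^n_j .
\]
By Proposition \ref{prop:apriori}, the last sum has expectation $o(n)$. Together with \eqref{eq:tau}, this shows that $A^n_T/n\to0$ in probability. Take $K=2^{\alpha n}$ in \eqref{eq:stab}. We obtain numbers $\pi_n\to0$ such that every energy solution $\tilde u$ satisfies
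\begin{equation}\label{eq:key}
P(\|\tilde u-v^n\|_{\mathcal E}^2>\delta)\le\pi_n+C\delta^{-1}2^{\alpha n}\|\tilde u_0-v_0^n\|_2^2 .
\end{equation}

\textbf{Step 3:} \emph{Existence.} Take $\tilde u=v^m$ with $m\ge n$. The right-hand side of \eqref{eq:key} is at most $\pi_n+C\delta^{-1}2^{-\alpha n}$. So $v^n$ converges in probability, in the norm $\|\cdot\|_{\mathcal E}$, to a process $u$ that is continuous in $L^2$ and adapted to the noise. Every term of \eqref{eq:vel} passes to the limit. So does the energy equality, since a uniform limit in probability of continuous local martingales is a continuous local martingale. This proves (1).

\textbf{Step 4:} \emph{Uniqueness and continuity.} Take $\tilde u=u^i$ in \eqref{eq:key}, let $i\to\infty$ and then $n\to\infty$. This proves (2); uniqueness is the case of a constant sequence.

\textbf{Step 5:} \emph{Bounded vorticity.} The functional
\[
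G_J(u)=\sup_{0<t\le T}(t\wedge t_J)\|\curl u_t\|_\infty
\]
is lower semicontinuous on $C([0,T];L^2)$. By monotonicity, $G_J(v^n)\le4\sup_{j\ge J}t_j\|\omega^n_{t_j}\|_\infty$. For large $J$, Proposition \ref{prop:apriori} and \eqref{eq:tau} give
\[
P(G_J(u)>\delta)\le\liminf_nP(G_J(v^n)>\delta)\le CR^{-2}+C(1+\delta^{-q})\sum_{j\ge J}\bar e_j^{\,q}.
\]
Hence $G_J(u)\to0$ in probability. Since $G_J$ is non-increasing in $J$, the convergence is almost sure. This proves (3).
\end{proof}

\appendix

\section{Estimating the It\^o correction}\label{app:A}

\begin{proof}[Proof of Lemma \ref{lem:symbol}]
Write $\xi=Re$ with $|e|=1$, and let $m_R=R^{2s}m(R\,\cdot)$. Then
\[
R^{2s-\beta}\A m(\xi)=\int\frac{|P_ne|^2\big(m_R(e+n)-m_R(e)-1_{|n|<1/2}\,n\cdot\nabla m_R(e)\big)}{(\mu^2R^{-2}+|n|^2)^{1+\alpha}}\,\rd n,
\]
because the inserted term is odd in $n$. For $|n|<1/2$ the integrand is $O(|n|^{-2\alpha})$. Since $P_ne=P_n(e+n)$, for $|n|\ge1/2$ it is bounded by a multiple of
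\[
|n|^{-2-2\alpha}\big(1+\min\{1,|e+n|\}^2|e+n|^{-2s}\big).
\]
These majorants are integrable, which proves the first bound in (1). The second follows from the same cancellation, without rescaling.

For (2), dominated convergence shows that, as $R\to\infty$ and uniformly in $\mu$, the integral tends to
\[
I=\mathrm{p.v.}\int k(z)(|z|^{-2s}-1)\,\rd z,\qquad k(z)=\frac{(e^\perp\cdot z)^2}{|z-e|^{4+2\alpha}},
\]
with the principal value taken at $z=e$. On $\{|z|>1\}$ we use the inversion $z\mapsto z/|z|^2$, a device familiar from the theory of turbulent spectra \cite{ZLF}. It turns $k(z)\rd z$ into $|z|^{2\alpha-4}k(z)\rd z$. It changes $B_\delta(e)$ by a set of area $O(\delta^3)$, on which the integrand is $O(\delta^{-1-2\alpha})$, so the principal value is unaffected. Hence
\[
I=\int_{|z|<1}k(z)(|z|^{-2s}-1)(1-|z|^{2s+2\alpha-4})\,\rd z,
\]
which is negative for $0<s<2-\alpha$.
\end{proof}

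\section{Estimating the transport terms}\label{app:B}

\begin{proof}[Proof of Lemma \ref{lem:ito}]
Let $m$ be an even symbol with $|\nabla^im|\lesssim_i\lan\xi\ran^{-2s-i}$ for all $i$. Put $\theta_j=\Delta_j\theta$ and
\[
y_j=2^{-js}\|\theta_j\|_2,\qquad d_j=2^{j(1-\alpha)}y_j,\qquad z_j=2^{-j(s+1-\alpha)}\|\theta_j\|_{2/\alpha}\lesssim y_j .
\]
For $i\le j$ and divergence-free $b$, let
\[
B_{ij}(b)=\lan b\theta_j,\nabla m\theta_i\ran+\lan b\theta_i,\nabla m\theta_j\ran .
\]

\textbf{Step 1:} \emph{Dyadic bounds.} Let $1/r_1+1/r_2=1/2$. If $j\ge i+3$, only the part $b_{\sim j}$ of $b$ with frequencies of order $2^j$ contributes. Integrating the second term by parts, we get
\[
|B_{ij}(b)|\lesssim2^{i(1-2s)}\|b_{\sim j}\|_{r_1}\|\theta_i\|_{r_2}\|\theta_j\|_2 .
\]
If $j\le i+2$, cut $m$ off smoothly near the frequencies of $\theta_i$ and $\theta_j$. The resulting kernel $G$ is even, and $\int|z||\nabla G|\lesssim2^{-2sj}$. Thus
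\begin{align*}
|B_{ij}(b)|&=\Big|\iint(b(x)-b(y))\cdot\nabla G(x-y)\theta_j(x)\theta_i(y)\Big|\\
&\lesssim2^{-2sj}\|\nabla b\|_{r_1}\|\theta_i\|_{r_2}\|\theta_j\|_2 .
\end{align*}
Taking $r_1=q$ in both cases gives
\begin{equation}\label{eq:B1}
|B_{ij}(b)|\lesssim2^{-(1-s+1/q)(j-i)}\,2^{(i+j)/q}y_iy_j\,\|\nabla b\|_q .
\end{equation}
Taking $r_1=2$ in the first case and $r_1=2/(1-\alpha)$ in the second gives $|B_{ij}(b)|\lesssim2^{-(2-s)(j-i)}z_id_j\|b\|_{\dot H^{1+\alpha}}$. By \eqref{eq:Q} and duality,
\begin{equation}\label{eq:B2}
\Big(\sum_kB_{ij}(\sigma_k)^2\Big)^{1/2}\lesssim2^{-(2-s)(j-i)}z_id_j .
\end{equation}

\textbf{Step 2:} \emph{It\^o's formula.} Let $B=2\sum_{i<j}B_{ij}+\sum_iB_{ii}$. For $m=\lan\xi\ran^{-2s}e^{-\eta|\xi|^2}$, It\^o's formula in $H^{-2}$ and \eqref{eq:corr} give
\[
\rd\lan\theta,m\theta\ran=\big[\lan\theta,(\A m)\theta\ran+B(b)\big]\rd t+\rd M,\qquad\rd M=\sum_kB(\sigma_k)\rd W^k .
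\]
Since $s\ge1-\alpha$, we have $D\le\|\theta\|_2^2$. So Lemma \ref{lem:symbol}(1), \eqref{eq:B1} and \eqref{eq:B2} allow us to let $\eta\to0$ by dominated convergence. They also give $[M]_t^{1/2}\lesssim t^{1/2}\sup\|\theta\|_2^2$, so $M$ is a martingale. Now \eqref{eq:ito} follows from Lemma \ref{lem:symbol} and from summing \eqref{eq:B1}.

\textbf{Step 3:} \emph{The bracket.} Let $y=\|\theta\|_{H^{-s}}$. By \eqref{eq:B2},
\[
(\rd[M]/\rd t)^{1/2}\lesssim\sum_{i\le j}2^{-(2-s)(j-i)}z_id_j .
\]
Let $n$ be a large integer. The terms with $j-i>n$ contribute at most $C2^{-(2-s)n}yD^{1/2}$. Those with $2^j\ell\le2^{-n}$ contribute at most $C2^{-n\beta/2}\ell^{-\beta/2}y^2$.

In the remaining terms, $2^i\ell\ge2^{-2n}$. Put $\vartheta'=(1-\alpha)/\gamma_q$, which lies in $(0,1)$ because $q>2/\alpha$. By the H\"older and Young inequalities,
\[
z_i\le y_i^{1-\vartheta'}\big(2^{-i(s+\gamma_q)}\|\theta_i\|_q\big)^{\vartheta'}\le2^{-n}y_i+C_n2^{-i(s+\gamma_q)}\|\theta\|_q .
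\]
So these terms contribute at most $D^{1/2}(C2^{-n}y+C'_n\ell^{s+\gamma_q}\|\theta\|_q)$. Choosing $n$ large in terms of $\delta$ gives \eqref{eq:QV}.
\end{proof}

\end{document}
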